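# The Fermi–Pasta–Ulam packet persists in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the periodic FPU chain with $N$ particles and small energy $\varepsilon$ per particle. We prove that energy placed in long waves, either in one mode or in a band of modes with random phases, stays at wave numbers $O(\varepsilon^{1/4})$ for times $\varepsilon^{-5/4+\delta}$. All constants are independent of $N$. For the Toda lattice the packet persists for all time. We also prove that much longer waves do spread to wave number $\varepsilon^{1/4}$, so this width is sharp. The main tool is a global, $N$-independent coercivity estimate for higher Toda integrals, derived from an exact sum-of-squares formula.

## 1. Introduction

### 1.1 Setting

The state is $x=(r,p)$, where $r_n$ is a bond elongation and $p_n$ a momentum. The equations are
$$\dot r_n=p_{n+1}-p_n,\qquad \dot p_n=V'(r_n)-V'(r_{n-1}),\qquad n\in\mathbb Z/N\mathbb Z. \tag{1.1}$$
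The potential is smooth, with $V(r)=r^2/2+r^3/6+O(r^4)$. Any potential with $V''(0)>0$ and $V'''(0)\ne0$ reduces to this form. The Toda potential is $e^r-1-r$. Fix an integer $\nu\ge3$ such that
$$V'(r)-(e^r-1)=O(r^\nu),\qquad\text{and put }\ \sigma=2\nu-1 .$$
One may always take $\sigma=5$. For data with no pointwise bound we will assume
$$cr^2\le V(r)\le C(1+|r|)^{d},\qquad |V'|\le C(1+V). \tag{G}$$
The FPU potential $r^2/2+r^3/6+\beta r^4/24$ satisfies (G) when $\beta>1/3$.

Write $S$ for the shift, $\partial=S-1$, and $\langle\cdot\rangle$ for the average over a period. The energy density is $e_n=p_n^2/2+V(r_n)$. With the unitary Fourier transform, the mode of wave number $\theta_k=2\pi k/N\in(-\pi,\pi]$ has energy $E_k=|\hat x_k|^2/2$.

### 1.2 Previous results

Fermi, Pasta, Ulam and Tsingou [9] observed that energy given to low modes stays in a packet of low modes. Numerical and formal work indicates that the packet has width $\varepsilon^{1/4}$, survives as $N\to\infty$ at fixed $\varepsilon$, and lasts forever in the Toda lattice [5, 6, 22]. The rigorous results are as follows.

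- Schneider–Wayne [23] and Bambusi–Ponno [3] justify the KdV approximation for times $\varepsilon^{-3/4}$. The latter obtain the packet for first-mode data with $\varepsilon\lesssim N^{-4}$.
- Bambusi–Maspero [2] treat $\varepsilon\ll N^{-4}$. They prove exponential localization for all time for Toda, and for times $\varepsilon^{-1}$ for FPU. They also show that their uniform bounds on Birkhoff coordinates fail beyond the scale $\varepsilon\sim N^{-4}$.
- Bambusi–Ponno [4] recently reached small *total* energy $N\varepsilon$, for times almost $(N\varepsilon)^{-1}$. They leave the thermodynamic limit open.
- For finite-energy data on $\mathbb Z$, Koch–Liu [15] prove uniform $H^1$ bounds for Toda, and [13, 15] extend the KdV approximation by logarithmic factors in time.
- At fixed $\varepsilon$, adiabatic invariants exist for times almost $\varepsilon^{-1}$ for Gibbs-distributed data [12, 17]. Such data are already in equipartition.

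The 2026 survey [1] reports no rigorous result that explains the FPU experiment and survives the thermodynamic limit.

### 1.3 Results

We measure states by the intensive quantity
$$\mathcal N_s(x)=\big\langle|\partial^sx|^2+|x|^{s+2}\big\rangle .$$
A wave of amplitude $\mu^2$ and wave number $O(\mu)$ has $\mathcal N_s=O(\mu^{2s+4})$.

**Theorem A (FPU).** *Assume (G). For every even $m\ge2$ and $\delta\in(0,1)$ there are $s,\mu_0,C$, independent of $N$, with the following property. If $0<\mu\le\mu_0$ and $\mathcal N_s(x(0))\le\mu^{2s+4}$, then for $|t|\le\mu^{-\sigma+\delta}$,*
$$\big\langle|\partial^mx(t)|^2\big\rangle\le C\mu^{2m+4},\qquad \Big|\frac1N\sum_kE_k(t)-\langle e\rangle\Big|\le C\mu^6 .$$
*If moreover $|\partial^jx_n(0)|\le\mu^{j+2}$ for all $n$ and $0\le j\le s$, then (G) is not needed.*

This applies to the usual initial data
$$x_n(0)=\operatorname{Re}\sum_{|\theta_k|\le\theta_*}\xi_ke^{i(\theta_kn+\varphi_k)},\qquad \xi_k\in\mathbb C^2,\quad\sum_k|\xi_k|^2=4\varepsilon, \tag{1.2}$$
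where the phases $\varphi_k$ are independent and uniform. Their expected harmonic energy per particle is $\varepsilon$.

**Corollary A.** *Assume (G), and fix $K,m,\delta,\eta>0$. There are $\varepsilon_0,C$ such that, for every $N$, $\varepsilon\le\varepsilon_0$ and $\theta_*\le K\varepsilon^{1/4}$, with probability at least $1-\eta$,*
$$\frac1N\sum_{|\theta_k|\ge\Lambda\varepsilon^{1/4}}E_k(t)\le C\Lambda^{-2m}\varepsilon\qquad\text{for all }\Lambda\ge1,\ |t|\le\varepsilon^{-\sigma/4+\delta}.$$
*If only one mode is excited, this holds for every phase and without (G).*

For Toda we use the Flaschka variables $u=(y,p)$, where $y=2(e^{r/2}-1)=r+O(r^2)$. Put
$$\mathcal N_s^+(u)=\mathcal N_s(u)+\big\langle|u|^{2s+2}+(-r-1)_+\big\rangle .$$
The added terms matter only where $x$ is not small.

**Theorem B (Toda).** *For every even $s\ge2$ the Toda integral $\mathcal E_s$ defined in (3.1) satisfies*
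$$C_s^{-1}\mathcal N_s^+\le\mathcal E_s\le C_s\mathcal N_s^+$$
*on the whole phase space, for every $N$. Hence every Toda solution satisfies $\mathcal N_s^+(u(t))\le C_s^2\mathcal N_s^+(u(0))$ for all $t\in\mathbb R$.*

**Corollary B.** *For Toda with data (1.2), $\varepsilon\le1$, $\mu=\max(\theta_*,\varepsilon^{1/4})$ and every even $s\ge 2$,*
$$\mathbb E\,\sup_{t\in\mathbb R}\frac1N\sum_{|\theta_k|\ge\Lambda\mu}|\hat u_k(t)|^2\le C_s\Lambda^{-2s}\varepsilon\qquad\text{for all }N\text{ and }\Lambda\ge1 .$$

**Theorem C (formation of the packet).** *For $\delta\in(0,1)$ there is $s$ such that, for each $K$, the following holds with suitable $c,C>0$. Suppose that initially*
$$\langle r\rangle=\langle p\rangle=0,\qquad\langle e\rangle=\varepsilon=\mu^4\le c,\qquad\mathcal N_s(x)\le K\mu^{2s+4},$$
*and that $N\le\mu^{-3}$. Then for $CN\mu^{-2}\le T\le\mu^{-\sigma+\delta}$,*
$$\frac1T\int_0^T\frac1N\sum_{c\mu\le|\theta_k|\le C\mu}E_k(t)\,dt\ge c\,\varepsilon .$$
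*For Toda there is no upper restriction on $T$.*

Theorem C covers first-mode data with $N^{-4}\lesssim\varepsilon\ll N^{-4/(3-\delta)}$. Repeating such solutions periodically gives examples at fixed $\varepsilon$ with $N$ arbitrarily large. The width $\varepsilon^{1/4}$ therefore cannot be reduced, even for much longer initial waves. The time $N\varepsilon^{-1/2}$ is the shock time predicted in [10].

In the regime $\varepsilon=R^2N^{-4}$ of [2], Proposition 6 below extends the lifetime from order $N^4$ to order $N^5$, for every fixed $R$.

Our tails decay like any prescribed power, whereas those of [2] are exponential. We do not claim that the time $\varepsilon^{-5/4}$ is optimal: the equipartition time observed in [5] is about $\varepsilon^{-9/4}$. The theorem of [4] concerns $\varepsilon\ll\theta_*^4$ and is not contained in Theorem A.

### 1.4 Method

The integrals $\mathcal E_s$ are higher sum rules of Killip–Simon type [14, 19]. Essentially the same integrals are used in [4], where their nonlinear part is treated as a remainder. At width $\varepsilon^{1/4}$ that part is as large as the quadratic part, so their sum must be shown to be coercive.

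We write $\mathcal E_s$ as a sum of squares when the Lax operator has no spectrum outside $[-2,2]$ (§3). We then remove the outer spectrum at a cost controlled by $\mathcal E_s$ itself (§4). A modified energy gives stability on rings of length polynomial in $1/\mu$ (§5), and finite propagation speed gives all $N$ (§6). Theorem C follows from a virial identity (§7).

Interpolation inequalities were applied to sum rules in [7]. See [21] for related estimates on the unit circle.

## 2. Weights and interpolation

Implicit constants never depend on $N$. Fix an order $s$ and a base weight $\omega$, with $\omega=2$ unless stated otherwise. For a periodic, possibly vector-valued sequence $u$, put
$$\lambda_n(u)=\max_{0\le j\le s}|\partial^ju_n|^{1/(j+\omega)} .$$
We write $\lambda_n^*$ for the maximum of $\lambda$ over a neighbourhood of $n$ of bounded size, which may grow from line to line. Thus $\langle(\lambda^*)^a\rangle\lesssim\langle\lambda^a\rangle$.

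**Lemma 1.** *For $0\le j<s$, integers $\ell\ge1$ and $\eta>0$,*
$$|\partial^ju_n|\lesssim\frac1\ell\sum_{|i-n|\le C\ell}\big(\ell^{-j}|u_i|+\ell^{s-j}|\partial^su_i|\big), \tag{2.1}$$
$$\big\langle|\partial^ju|^{2(s+\omega)/(j+\omega)}\big\rangle\le\eta\langle|\partial^su|^2\rangle+C_\eta\big\langle|u|^{2(s+\omega)/\omega}\big\rangle . \tag{2.2}$$
*In particular, $\langle\lambda(u)^{2s+4}\rangle\asymp\mathcal N_s(u)$ when $\omega=2$.*

*Proof.* Let $A=\ell^{-1}(1+S+\dots+S^{\ell-1})$. Then $\partial A=(S^\ell-1)/\ell$ and $1-A=B\partial$, where the kernel of $B$ is bounded by $1$ and supported in an interval of length $\ell$. Choose polynomials with $1=X^sR_1(X)+(1-X)^sR_2(X)$. Then
$$\partial^j=\ell^{-j}(S^\ell-1)^jA^{s-j}R_1(A)+R_2(A)(1-A)^jB^{s-j}\partial^s,$$
which gives (2.1).

Let $M$ be the centred maximal operator. Since $M\partial^su\lesssim Mu$, we can optimize over $\ell\ge1$ to get
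$$|\partial^ju|\lesssim(Mu)^{1-j/s}(M\partial^su)^{j/s},$$
a discrete form of the inequality in [18]. Young's inequality and the maximal theorem give (2.2). ∎

A *monomial* is a product of components of factors $S^i\partial^ju$. Such a factor has *order* $j$ and *weight* $j+\omega$, and weights add under multiplication. We use three elementary rules.

**(W1)** The operator $\partial$ raises the weight by at least one, because
$$\partial(fg)=(Sf)\partial g+g\,\partial f=f\,\partial g+g\,\partial f+\partial f\,\partial g.$$
An unwanted difference can always be expanded as $S-1$.

**(W2)** If $u$ is bounded and $w\le s+\omega$, a monomial of weight at least $w$ is $O((\lambda^*)^w)$. Indeed, $\lambda\lesssim1$, and a factor of order above $s$ is $O((\lambda^*)^{s+\omega})$.

**(W3)** If $u$ and $\phi(u)$ are bounded, $\phi$ is smooth near $0$ and $\phi(0)=0$, then $\lambda(\phi(u))\lesssim\lambda^*(u)$. To see this, write $\phi$ as a polynomial plus $O(|u|^{s+2})$ and use (W1) and (W2).

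## 3. Toda integrals as sums of squares

Throughout §§3–4, $s\ge2$ is even and $q=s+1$.

### 3.1 The integrals

Let $a_n=e^{r_n/2}=1+y_n/2$. Let $J$ be the periodic Jacobi operator on $\ell^2(\mathbb Z)$ given by
$$(J\psi)_n=a_{n-1}\psi_{n-1}+p_n\psi_n+a_n\psi_{n+1},$$
and write $\tau(A)=\langle A_{nn}\rangle$ for the trace per site. We use these standard facts [24, 25].

- The Toda flow conserves $\langle\log a\rangle$ and every $\tau(J^k)$.
- The Lyapunov exponent $\gamma(E)$, which is $N^{-1}$ times the logarithm of the larger modulus of the two Floquet multipliers, satisfies the Thouless formula
$$\gamma(E)=\tau(\log|E-J|)-\langle\log a\rangle\ge0 .$$
- For $E\ge\sup\operatorname{spec}J$, the equation $J\psi=E\psi$ has a positive Floquet solution.

Write $(2\sin\theta)^{2q}=\sum_jb_je^{ij\theta}$, and let $T_j$ be the Chebyshev polynomials. Define
$$P(\xi)=-\sum_{j=1}^{2q}\frac{2b_j}{j}T_j(\xi/2),\qquad\mathcal E_s=\tau(P(J))-b_0\langle\log a\rangle . \tag{3.1}$$

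**Lemma 2.** *Let $G(\xi)=\int_2^{|\xi|}(t^2-4)^{s+1/2}dt$ for $|\xi|\ge2$, and $G=0$ on $[-2,2]$. Then $\mathcal E_s\ge\tau(G(J))\ge0$.*

*Proof.* For real $\xi=\zeta+1/\zeta$ with $|\zeta|\le1$, the Fourier series of the logarithm gives
$$\frac1{2\pi}\int_0^{2\pi}(2\sin\theta)^{2q}\log|\xi-2\cos\theta|\,d\theta=-b_0\log|\zeta|-\sum_{j\ge1}\frac{2b_j}j\operatorname{Re}\zeta^j .$$
For $|\zeta|=1$ this equals $P(\xi)$. For $\zeta=\pm e^{-t}$ it equals
$$P(\xi)+\int_0^t(2i\sinh t')^{2q}dt'=P(\xi)-G(\xi),$$
since $q$ is odd. By the Thouless formula, $\mathcal E_s-\tau(G(J))$ is therefore the mean over $\theta$ of $(2\sin\theta)^{2q}\gamma(2\cos\theta)\ge0$. ∎

Let $J_I$ be the restriction of $J$ to a finite interval $I$. For any even convex $H\ge0$,
$$\sum_{n\in I}H(J)_{nn}\ge H(\|J_I\|). \tag{3.2}$$
Indeed, the left side dominates $(\psi,H(J)\psi)$ for an extremal unit eigenvector $\psi$ of $J_I$, and Jensen's inequality applies.

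### 3.2 The sum of squares

A $2N$-periodic sequence $c_k\in(-1,1)$ defines a state through the Geronimus relations [24]:
$$a_n^2=(1-c_{2n})(1-c_{2n+1}^2)(1+c_{2n+2}),\qquad p_n=(1-c_{2n})c_{2n+1}-(1+c_{2n})c_{2n-1}. \tag{3.3}$$

Every state with $\|J\|\le2$ arises in this way. Replacing $p$ by $-p$ gives an operator unitarily equivalent to $-J$, so both operators have positive Floquet solutions $\psi^\pm$ at $E=2$. The ratios $v_n^\pm=a_n\psi^\pm_{n+1}/\psi^\pm_n$ are positive and periodic, and they satisfy
$$v_n^\pm\pm p_n+a_{n-1}^2/v_{n-1}^\pm=2 .$$
Define $c$ by $v_n^\pm=(1-c_{2n})(1\mp c_{2n+1})$. Then $c_{2n}<1$ and $|c_{2n+1}|<1$. The sum and difference of the two equations give (3.3), and the first relation in (3.3) forces $c_{2n}>-1$.

Let $f_k$ be the Schur function with parameters $c_k,c_{k+1},\dots$ These are analytic maps of the unit disc into itself, and
$$f_k=\frac{c_k+zf_{k+1}}{1+c_kzf_{k+1}} . \tag{3.4}$$
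The Taylor coefficient $[z^j]f_k$ is a real polynomial in $c_k,\dots,c_{k+j}$. Put
$$X_{m,l}(k)=[z^{2q}]\;(1-z^2)^q\,z^l\,f_k(z)^m .$$

**Proposition 3.** *For states of the form (3.3), with the average taken over $k$,*
$$\mathcal E_s=\sum_{m\ge1}\frac1m\sum_{l=0}^{m-1}\big\langle X_{m,l}^2\big\rangle . \tag{3.5}$$

*Proof.* We first identify
$$g(z)=\frac1N\sum_{k=1}^{2N}\log(1+c_kzf_{k+1}(z)).$$
Define $Y_k$ by $Y_0=1$ and $Y_k=(1+c_kzf_{k+1})Y_{k+1}$. Put
$$\phi_k=(1+zf_{k+1})Y_{k+1}=\frac{(1+f_k)Y_k}{1+c_k},\qquad A_k=(1-c_k)(1+c_{k+1}).$$
From (3.4) we get $\phi_{k-1}+zA_k\phi_{k+1}=(1+z)\phi_k$. Apply this twice, and use $A_{2n-1}+A_{2n}=2+p_n$ and $A_{2n}A_{2n+1}=a_n^2$. The result is
$$z^{-1}\phi_{2n-2}+p_n\phi_{2n}+za_n^2\phi_{2n+2}=(z+z^{-1})\phi_{2n}.$$
Thus $\psi_n=z^na_0\cdots a_{n-1}\phi_{2n}$ is a Floquet solution at energy $z+1/z$, with multiplier $z^Ne^{-Ng(z)}\prod a_n$. For small $z>0$ this is the smaller multiplier. The Thouless formula gives
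$$g(z)=\tau\big(\log(1-zJ+z^2)\big)=\sum_{j\ge1}t_jz^j,\qquad t_j=-\tfrac2j\,\tau(T_j(J/2)).$$
Put also $t_0=-2\langle\log a\rangle=-N^{-1}\sum_k\log(1-c_k^2)$.

Next, (3.4) implies the two-point identity
$$\frac{1-f_k(z)f_k(\zeta)}{1-z\zeta f_{k+1}(z)f_{k+1}(\zeta)}=\frac{1-c_k^2}{(1+c_kzf_{k+1}(z))(1+c_k\zeta f_{k+1}(\zeta))}.$$
Take logarithms, sum over a period, and divide by $-N(1-z\zeta)$. With locally uniform convergence in the bidisc,
$$2\sum_{m\ge1}\frac1m\sum_{l=0}^{m-1}\big\langle z^lf(z)^m\,\zeta^lf(\zeta)^m\big\rangle=\frac{t_0+g(z)+g(\zeta)}{1-z\zeta}=\sum_{i,j\ge0}t_{|i-j|}z^i\zeta^j .$$
Apply the functional $h\mapsto[z^{2q}](1-z^2)^qh$ in each variable. Since $|1-e^{2i\theta}|^{2q}=(2\sin\theta)^{2q}$, the right side becomes $\sum_jb_jt_{|j|}=2\mathcal E_s$. ∎

Let $\nabla c_k=c_{k+2}-c_k$. Polynomials in $c_0,c_1,\dots$ are polynomials in the independent variables $\nabla^jc_0$ and $\nabla^jc_1$. We give these variables weight $j+1$.

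**Lemma 4.** *For $l<m$, the polynomial $X_{m,l}=X_{m,l}(0)$ has weight at least $q+1$, and its factors have order at most $q$. Moreover:*

1. *the linear part of $X_{1,0}$ is $\nabla^qc_0$;*
2. *the part of $X_{q+1,0}$ of weight $q+1$ is at least $|c_0|^{q+1}$;*
3. *$X_{m,2q}=c_0^m$.*

*Proof.* Two applications of (3.4) give
$$(1-z^2)f_0=c_0+zc_1+z^2\nabla f_0-zc_0f_0f_1-z^2c_1f_1f_2 .$$
Shifting the index does not lower weights, and $\nabla$ raises them. By induction on $w\ge1$, the part of $f_0$ of weight $w$ is a rational function of $z$, with denominator $(1-z^2)^w$, which is $O(1/z)$ at infinity.

The same is then true of $z^lf_0^m$ for $l<m$. If $w\le q$, multiplication by $(1-z^2)^q$ gives a polynomial of degree less than $2q$, which contributes nothing to $X_{m,l}$. The bound on the orders holds because $X_{m,l}$ depends only on $c_0,\dots,c_{2q}$.

The linear part of $f_0$ is $\sum c_jz^j$, which gives (1). Its part of weight one is $(c_0+zc_1)/(1-z^2)$. So the expression in (2) is
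$$\sum_{i\text{ even}}\binom{q+1}ic_0^{q+1-i}c_1^i,$$
whose terms are nonnegative because $q+1$ is even. Finally, (3) follows from $f_0(0)=c_0$. ∎

### 3.3 The form of $\mathcal E_s$ in the Flaschka variables

Let $Z(y)$ be $-b_0$ times the difference between $\log(1+y/2)$ and its Taylor polynomial of degree $2s+2$. Then
$$Z(0)=0,\qquad dZ/dr=-\tfrac12b_0(y/2)^{2s+2}. \tag{3.6}$$

**Lemma 5.** *For all states,*
$$\mathcal E_s=\big\langle\tfrac12|\partial^su|^2+R_s(u)+Z(y)\big\rangle . \tag{3.7}$$
*Here $R_s$ is a linear combination, independent of $N$, of monomials of weight at least $2s+4$ whose factors have order at most $s-1$.*

*Proof.* By (3.1), $\mathcal E_s-\langle Z\rangle=\langle Q\rangle$ for a polynomial $Q$ in $u_n,\partial u_n,\partial^2u_n,\dots$ that does not depend on $N$. Suppose that its part $Q_w$ of lowest weight has $w<2s+4$.

Take smooth $1$-periodic functions $A,B$, and put $h=1/N$, $c_{2n}=hA(hn)$, $c_{2n+1}=hB(hn)$. By (3.3),
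$$\partial^ju_n=h^{j+2}\big(U^{(j)}(hn)+O(h)\big),\qquad U=(A'-A^2-B^2,\ B'-2AB).$$
Hence $\mathcal E_s=h^w\int_0^1Q_w(U,U',\dots)+O(h^{w+1})$.

On the other hand, (3.5) and Lemma 4 give $\mathcal E_s=O(h^{2s+4})$. For the terms with $m>q$, use that $|f_k|\le2\max|c|=O(h)$ on $|z|\le1/2$. It follows that $\int Q_w(U,U',\dots)=0$.

Now $U_1\pm U_2=W_\pm'-W_\pm^2$, where $W_\pm=A\pm B$. The map $W\mapsto W'-W^2$ from $C^1$ to $C^0$ has invertible derivative at $W=1$. So its values on smooth functions include all smooth periodic functions uniformly close to $-1$. The polynomial functional $\int Q_w$ therefore vanishes for all smooth periodic $U$.

Such a differential polynomial is a total derivative [20]: $Q_w=\tilde Q'$, with $\tilde Q$ of weight $w-1$. Replacing $Q$ by $Q-\partial\tilde Q$ preserves $\langle Q\rangle$ and raises the lowest weight. After finitely many steps, $Q$ has weight at least $2s+4$.

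The linear terms of $Q$ now have zero average. For fixed $N$ and $c\to0$, (3.3) and (3.5) give
$$u_n=(\nabla c_{2n},\nabla c_{2n-1})+O(c^2),\qquad\mathcal E_s=\langle(\nabla^qc)^2\rangle+O(c^3).$$
So the quadratic part of $\mathcal E_s$ equals $\frac12\langle|\partial^su|^2\rangle$ on sequences of mean zero. Both forms are translation invariant and vanish on constants, so they agree everywhere.

Consider finally a monomial of degree $k\ge3$. Expand unwanted differences until exactly $\max(0,2s+4-2k)\le2s-2$ remain. If a factor has order at least $s$, sum by parts until its order is $s-1$. The other factors then have total order at most $s-1$. ∎

## 4. Proof of Theorem B

If $|y_n|,|p_n|\le10$ for all $n$, the upper bound follows from (3.6), (3.7) and Lemma 1. Steps 1 and 2 prove the lower bound for such states. Step 3 removes the restriction from both bounds.

**Step 1: $\|J\|\le2$.** Represent the state by (3.3), and put
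$$\Gamma_k=\max_{0\le j\le q}\ \max_{i=0,1}|\nabla^jc_{k+i}|^{1/(j+1)}\lesssim1 .$$
Let $\Gamma^-_k$ be the same maximum over $j<q$. A nonlinear monomial of weight $q+1$ has only factors of order less than $q$. Lemma 4 therefore gives
$$|c|^{2q+2}\lesssim X_{q+1,0}^2+\Gamma^{2q+4},\qquad|\nabla^qc|^2\lesssim X_{1,0}^2+(\Gamma^-)^{2q+2}+\Gamma^{2q+4}.$$
Apply (2.2), with order $q$ and $\omega=1$, to the even and odd subsequences of $c$. Together with (3.5), this yields
$$\langle\Gamma^{2q+2}\rangle\lesssim\mathcal E_s+\langle\Gamma^{2q+4}\rangle .$$
If $\Gamma_k>\eta$, some nearby $|c_i|$ is bounded below in terms of $\eta$. Hence
$$\langle\Gamma^{2q+4}\rangle\le\eta^2\langle\Gamma^{2q+2}\rangle+C_\eta\langle c^{4q+2}\rangle .$$
By (3.5) and Lemma 4(3),
$$\sum_{m>2q}\frac1m\langle c^{2m}\rangle\le\mathcal E_s . \tag{4.1}$$
Choosing $\eta$ small, we obtain $\langle\Gamma^{2s+4}\rangle\lesssim\mathcal E_s$.

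By (3.3), $p_n$ and $a_n^2-1$ have weight at least two in $c$. Rules (W1)–(W3) give $\lambda_n(u)\lesssim\Gamma^*_{2n}$, so $\mathcal N_s(u)\lesssim\mathcal E_s$.

If $r_n<-1$, then (3.3) shows that $-\log(1-|c_k|)\ge|r_n|/3$ for some $k\in\{2n,2n+1,2n+2\}$. For that $k$ we have $|r_n|\lesssim\sum_{m>2q}c_k^{2m}/m$. By (4.1) and the boundedness of $u$, we conclude that $\mathcal N_s^+\lesssim\mathcal E_s$.

**Step 2: $|y_n|,|p_n|\le10$.** We construct a bounded periodic sequence $W\ge0$ such that
$$\pm J\le2+W,\qquad\langle\lambda(W)^{2s+4}\rangle\lesssim\mathcal E_s . \tag{4.2}$$
The idea of locating bound states scale by scale appears in [8].

For $\ell=1,2,4,\dots$, call $I=\{n:|n-i|<\ell\}$, with $i\in\mathbb Z$, an *$\ell$-interval*. Call it *heavy* if $\|J_I\|>2+\ell^{-2}$. Take the indicator of the $\ell$-neighbourhood of all heavy $\ell$-intervals, and mollify it at scale $\ell$. This gives a periodic $W_\ell\ge0$ that equals $1$ on every heavy $\ell$-interval and satisfies
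$$|\partial^jW_\ell|\lesssim\ell^{-j}1_{\Omega_\ell}\qquad(0\le j\le s).$$
Here $\Omega_\ell$ is the set of sites within distance $C\ell$ of a heavy $\ell$-interval. Put $W=C_0\sum_\ell\ell^{-2}W_\ell$, with $C_0$ large.

We claim that every real $\psi$ supported in an $\ell$-interval satisfies
$$|(\psi,J\psi)|\le\sum_n\Big(2+\ell^{-2}+C_0\sum_{\ell'\le\ell}\ell'^{-2}W_{\ell'}(n)\Big)\psi_n^2 .$$
This is clear if the interval is not heavy. For a heavy interval with $\ell=1$, it follows from the boundedness of $J$.

For a heavy interval with $\ell\ge2$, choose $\chi$ supported in an $(\ell/2)$-interval, with $\sum\chi^2=1$ and $\sum(\partial\chi)^2\lesssim\ell^{-2}$. Its translates $\chi_i$ satisfy the IMS localization identity
$$(\psi,J\psi)-\sum_i(\chi_i\psi,J\chi_i\psi)=\Big(\sum(\partial\chi)^2\Big)\sum_na_n\psi_n\psi_{n+1}=O(\ell^{-2})\|\psi\|^2 .$$
Apply the claim at scale $\ell/2$ to each $\chi_i\psi$. The errors of size $O(\ell^{-2})$ are absorbed by $C_0\ell^{-2}W_\ell$, since $W_\ell=1$ on the support of $\psi$. This proves the claim by induction. Letting $\ell\to\infty$ gives the first part of (4.2).

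For the second part, apply (3.2) to $H_\ell(\xi)=(|\xi|-2-\ell^{-2}/2)_+$. For $n\in\Omega_\ell$ we get
$$\sum_{|i-n|\le C'\ell}H_\ell(J)_{ii}\ge\ell^{-2}/2.$$
Averaging over $n$ gives $\ell^{-3}\langle1_{\Omega_\ell}\rangle\lesssim\tau(H_\ell(J))$. Summing geometric series, we also have
$$\lambda(W)\lesssim\sup_\ell\ell^{-1}1_{\Omega_\ell},\qquad\sum_\ell\ell^{-2s-1}H_\ell(\xi)\lesssim(|\xi|-2)_+^{s+3/2}\lesssim G(\xi).$$
By Lemma 2,
$$\langle\lambda(W)^{2s+4}\rangle\lesssim\sum_\ell\ell^{-2s-4}\langle1_{\Omega_\ell}\rangle\lesssim\tau(G(J))\le\mathcal E_s .$$
This proves (4.2).

Now let $v=(1+W/2)^{-1/2}$ and $\tilde J=vJv$. Then $\|\tilde J\|\le2$. The corresponding state $\tilde u$ has $\tilde a_n=a_nv_nv_{n+1}$ and $\tilde p_n=p_nv_n^2$.

Write $\alpha=\lambda^*(W)$ and $\Lambda=\alpha+\lambda^*(u)\lesssim1$. The difference $\tilde u-u$ is a polynomial in $u$, $v-1$ and $Sv-1$, and each term contains one of the last two. By (W3) and the Leibniz rule,
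$$|\partial^j(\tilde u-u)|\lesssim\alpha^2\Lambda^j\quad(0\le j\le s),\qquad|\tilde r-r|\lesssim\alpha^2 .$$
Consequently each term in (3.7) changes by $O(\alpha^2\Lambda^{2s+2})$; for $Z$, use (3.6). The same holds for each term of $\mathcal N_s^+$, since $(-r-1)_+$ changes only where $\Lambda\gtrsim1$.

Young's inequality and (4.2) give
$$\langle\alpha^2\Lambda^{2s+2}\rangle\le\eta\mathcal N_s^+(u)+C_\eta\mathcal E_s(u).$$
Applying Step 1 to $\tilde u$, we find $\mathcal N_s^+(u)\le C\eta\,\mathcal N_s^+(u)+C_\eta'\mathcal E_s(u)$. Take $\eta$ small.

**Step 3: arbitrary states.** Obtain $u'$ from $u$ by replacing each component $y_n$ or $p_n$ of modulus greater than $10$ by zero. Let
$$Y=\big\langle|u|^{2s+2}1_{\max(|y|,|p|)>10}\big\rangle .$$
Since $y>-2$, only positive values of $r$ are changed. Since $\deg P=2s+2$,
$$|\mathcal E_s(u)-\mathcal E_s(u')|+|\mathcal N_s^+(u)-\mathcal N_s^+(u')|\lesssim Y .$$
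Clearly $Y\le\mathcal N_s^+(u)$. Also $\|J_{\{n,n+1\}}\|\ge\max(a_n,|p_n|)$, so (3.2) and Lemma 2 give $Y\lesssim\tau(G(J))\le\mathcal E_s(u)$. Both bounds for $u$ now follow from those for $u'$. ∎

## 5. FPU on a ring of controlled length

**Proposition 6.** *For even $s\ge2$ there is $c>0$ with the following property. Consider (1.1) on a ring of $L$ sites, and suppose that*
$$L^{-1}\le\kappa\le c,\qquad L\,\mathcal N_s(x(0))\le\kappa^{2s+3}.$$
*Then for $|t|\le c\kappa^{-\sigma}$ and all even $m$ with $2\le m\le s$,*
$$\sup_n|x_n(t)|\lesssim\kappa^2,\qquad\mathcal N_m(x(t))\lesssim\mathcal N_m(x(0)).$$
*For Toda this holds for all $t$.*

*Proof.* By (2.1) with $\ell\asymp1/\kappa$ and Hölder's inequality, any sequence with
$$L\,\mathcal N_s(u)\le K\kappa^{2s+3} \tag{5.1}$$
satisfies $|\partial^ju|\le C_K\kappa^{j+2}$ for $j<s$. In particular $x(0)$ is uniformly small. For uniformly small states, (W3) and Lemma 1 give $\mathcal N_m(x)\asymp\mathcal N_m(u)\asymp\mathcal N_m^+(u)$. We work on a time interval on which (5.1) holds, and choose $K$ at the end.

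Put $\Phi(y)=V'(r)-(e^r-1)=O(y^\nu)$. The equations become
$$\dot y=(1+y/2)\partial p,\qquad\dot p=S^{-1}\partial\big(y+y^2/4+\Phi(y)\big).$$
Define the modified energy
$$\mathcal F_m=\mathcal E_m+\tfrac12\big\langle\Psi(y)(\partial^my)^2\big\rangle,\qquad\Psi=\frac{\Phi'}{1+y/2}.$$
By Theorem B, $\mathcal F_m\asymp\mathcal N_m(u)$, with constants independent of $K$ once $\kappa$ is small. We claim that
$$|\dot{\mathcal F}_m|\le C_K\kappa^\sigma\mathcal N_m(u). \tag{5.2}$$

Let $\lambda$ be defined with order $m$. Call a monomial *admissible* if it has weight at least $2m+4+\sigma$, all its factors have order at most $m$, and at most two have order $m$. A factor of order $j<m$ is $O_K(\min(\kappa,\lambda^*)^{j+2})$. So an admissible monomial is $O_K(\kappa^\sigma(\lambda^*)^{2m+4})$, and its average obeys the bound in (5.2). Terms containing Taylor remainders of $\Phi$ or $\Psi$ of high enough order obey the same bound.

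Since Toda conserves $\mathcal E_m$, only the term $S^{-1}\partial\Phi$ in $\dot p$ contributes to $\dot{\mathcal E}_m$. In $R_m$ it replaces one factor $\partial^jp$, with $j\le m-1$, by a shift of $\partial^{j+1}\Phi(y)$. This raises the weight by at least $2\nu-1=\sigma$ and produces admissible monomials. The quadratic part of $\mathcal E_m$ contributes
$$\langle S\partial^mp\cdot\partial^{m+1}\Phi(y)\rangle .$$

In the derivative of the correction, the term $\Psi'(y)\dot y(\partial^my)^2$ is admissible. So are the Leibniz terms
$$\Psi(y)\,\partial^my\,\partial^iy\,S^i\partial^{m+1-i}p,\qquad1\le i\le m.$$
The remaining term is $\langle\Phi'(y)\partial^my\,\partial^{m+1}p\rangle$. After summation by parts, all that is left of $\dot{\mathcal F}_m$ is
$$\big\langle S\partial^mp\cdot\partial\big[\partial^m\Phi(y)-\Phi'(y)\partial^my\big]\big\rangle .$$

Consider a Taylor term $\Phi=y^k$, with $k\ge\nu$. By (W1), every monomial of $\partial[\cdots]$ has at least $m+1$ differences, spread over at least two factors. Expand unwanted differences until exactly $m+1$ remain, still on at least two factors. Each order is then at most $m$, and at most one equals $m$. After multiplication by $S\partial^mp$, the weight is $2m+3+2k\ge2m+4+\sigma$. These terms are admissible, which proves (5.2).

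Gronwall's inequality gives
$$\mathcal N_m(u(t))\le Ce^{C_K\kappa^\sigma|t|}\mathcal N_m(u(0)).$$
Take $m=s$, choose $K$ large, and then choose $c$ small. This improves (5.1) for $|t|\le c\kappa^{-\sigma}$ and closes the continuity argument. For Toda, $\dot{\mathcal F}_m=0$, so there is no restriction on $t$. ∎

## 6. The thermodynamic limit

### Proof of Theorem A

Put
$$T=\mu^{-\sigma+\delta},\qquad\kappa=\mu^{1-\delta/(2\sigma)},\qquad L=\lceil\mu^{-2\sigma-2}\rceil .$$
Then $T\kappa^\sigma=\mu^{\delta/2}$ and $T\le\mu\sqrt L$. Choose an even $s\ge\max(m,2d)$ so large that
$$L\mu^{2s+4}\kappa^{-2s-3}\le\mu^{4m+8} \tag{6.1}$$
for small $\mu$. Regard the solution as a periodic sequence on $\mathbb Z$. Replacing $N$ by a multiple changes no average, so we may assume that $L$ divides $N$.

Let $\lambda=\lambda(x(0))$, with order $s$. Call a site $n_0$ *good* if
$$M(\lambda^{2s+4})(n_0)\le\kappa^{2s+3}/L . \tag{6.2}$$
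Divide the ring into blocks of $L$ sites. Call a block good if it contains a good site, and let $\Omega$ be the union of the other blocks. The weak maximal inequality, Lemma 1 and (6.1) give
$$|\Omega|/N\lesssim\mu^{4m+8}. \tag{6.3}$$

**A comparison solution.** Fix a good block and a good site $n_0$ in it. Multiply $x(0)$ by a cutoff, smooth at scale $L$, that equals $1$ for $|n-n_0|\le3L$ and vanishes for $|n-n_0|\ge4L$. Let $\tilde x$ solve (1.1) with these data on a ring of $10L$ sites centred at $n_0$. By the Leibniz rule,
$$L\,\mathcal N_j(\tilde x(0))\lesssim\sum_{|n-n_0|\le5L}(\lambda_n+L^{-1})^{2j+4}\qquad(j\le s).$$
For $j=s$ this is $O(\kappa^{2s+3})$, by (6.2). Apply Proposition 6 with a constant multiple of $\kappa$. For $|t|\le T$ it gives
$$\sup|\tilde x(t)|\lesssim\kappa^2,\qquad L\,\mathcal N_m(\tilde x(t))\lesssim\sum_{|n-n_0|\le5L}(\lambda_n+\mu)^{2m+4}. \tag{6.4}$$

**Local energy of the true solution.** We must exclude a fast influx of energy from distant regions. We use local energy estimates in the spirit of [16]. For $R\ge L$ let
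$$Y(R)=\sup_{|t|\le T}\frac1R\sum_{|n-n_0|\le R}(1+e_n(t)).$$
By (G), $e_n(0)\lesssim1+\lambda_n^{2s+4}$. So (6.2) shows that the initial energy within distance $2R$ of $n_0$ is $O(R)$.

The energy balance is
$$\dot e_n=p_{n+1}V'(r_n)-p_nV'(r_{n-1}). \tag{6.5}$$
Sum this against a cutoff of slope $O(1/R)$, and use $|p|\lesssim e^{1/2}$ and $|V'|\lesssim1+e$. We get
$$Y(R)\le C_1+CTR^{-1/2}Y(2R)^{3/2}\le C_1+C\mu\,Y(2R)^{3/2}.$$
For $R\ge N$, energy conservation gives $Y(R)\le C_1$, after enlarging $C_1$ if necessary. For small $\mu$, downward induction along $R=2^j\cdot4L$ gives $Y(4L)\le2C_1$. In particular,
$$e_n(t)\lesssim L\qquad\text{for }|n-n_0|\le4L,\ |t|\le T .$$

**The two solutions agree near the block.** For $|\tilde r|\le1$, (G) implies $|V'(r)-V'(\tilde r)|\lesssim(1+V(r))|r-\tilde r|$. Put
$$\Delta_n=\sqrt L\,|r_n-\tilde r_n|+|p_n-\tilde p_n|.$$
Then $\Delta_n\lesssim L$ for $|n-n_0|\le4L$. For $|n-n_0|\le3L$ the initial data agree, so
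$$\Delta_n(t)\le C\sqrt L\,\Big|\int_0^t\max_{|i-n|\le1}\Delta_i(t')\,dt'\Big| .$$
Iterating $L$ times gives, for small $\mu$,
$$\Delta_n(t)\le CL\frac{(C\sqrt L\,T)^L}{L!}\le e^{-L}\qquad(|n-n_0|\le2L,\ |t|\le T). \tag{6.6}$$

**Summation.** Sum (6.4) over the good blocks, whose windows have bounded overlap. By (6.6) and Jensen's inequality,
$$\frac1N\sum_{n\notin\Omega}\big(|\partial^mx_n(t)|^2+|x_n(t)|^{m+2}\big)\lesssim\langle(\lambda+\mu)^{2m+4}\rangle\lesssim\mu^{2m+4}. \tag{6.7}$$

Every boundary point of $\Omega$ is adjacent to a good block. Near such a point $|x(t)|\lesssim\kappa^2$, so the flux in (6.5) is bounded there. There are at most $2|\Omega|/L$ boundary points, and $T\le L$. Since $\langle e(0)^2\rangle\lesssim1$, Cauchy–Schwarz and (6.3) give
$$\frac1N\sum_{n\in\Omega}e_n(t)\lesssim\Big(\frac{|\Omega|}N\Big)^{1/2}+\frac{|\Omega|}N\lesssim\mu^{2m+4}. \tag{6.8}$$
As $|x|^2\lesssim e$, the same bound holds for $N^{-1}\sum_\Omega|\partial^mx|^2$. Together with (6.7), this proves the first assertion.

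Outside $\Omega$ we have $|e-|x|^2/2|\lesssim|x|^3$. So (6.7), (6.8) and Hölder's inequality prove the second assertion.

Under the pointwise hypothesis, (6.1) shows that every site is good, and hence $\sup|x(t)|\lesssim\kappa^2$. We may therefore change $V$ outside a fixed neighbourhood of $0$ so that (G) holds, without changing the solution. ∎

### Proof of the corollaries

By Hoeffding's inequality, the data (1.2) satisfy $\mathbb P(|x_n|>a)\lesssim e^{-ca^2/\varepsilon}$. Hence
$$\mathbb E\,\mathcal N_s(x(0))\lesssim\theta_*^{2s}\varepsilon+\varepsilon^{(s+2)/2}.$$
In the setting of Corollary A, Markov's inequality shows that Theorem A applies with $\mu=C\varepsilon^{1/4}$, with probability at least $1-\eta$. Parseval's identity gives the tail bound. A single mode satisfies the pointwise hypothesis for every phase.

For Corollary B, rule (W3) and Lemma 1 give
$$\mathcal N_s^+(u)\lesssim\mathcal N_s(x)+\langle e^{C|x|}1_{|x|>1}\rangle.$$
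So $\mathbb E\,\mathcal N_s^+(u(0))\lesssim\mu^{2s}\varepsilon$. Apply Theorem B and Parseval's identity. ∎

## 7. Formation of the packet: proof of Theorem C

Apply Proposition 6 with $\kappa=\mu^{1-\delta/(2\sigma)}$, with $s$ large, and with a multiple $L\in[\mu^{-3},2\mu^{-3}]$ of $N$. On the relevant time interval it gives $\sup|x|\ll1$ and
$$\langle\lambda(x)^{12}\rangle\lesssim\mu^{12}, \tag{7.1}$$
where $\lambda$ has order four. We now use an interaction identity of the kind familiar from compensated compactness [11].

Place $r_n$ at the point $n+\frac12$, and write
$$Df=f(\cdot+\tfrac12)-f(\cdot-\tfrac12),\qquad\bar f=\tfrac12\big(f(\cdot+\tfrac12)+f(\cdot-\tfrac12)\big).$$
In this section put $F=V'(r)$, $e=p^2/2+\bar V$ and $\Pi=r\bar p$. Then $\langle e\rangle=\varepsilon$. The product rule $D(\bar fg)=f\,Dg+\overline{g\,Df}$ gives
$$\dot r=Dp,\qquad\dot p=DF,\qquad\dot e=D(F\bar p),\qquad\dot\Pi=Dh+\rho,$$
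where
$$h=p^2/2+\bar r\bar F-\bar V,\qquad\rho=\overline{DV-\bar F\,Dr}.$$
By the trapezoid rule, $\langle|\rho|\rangle\lesssim\langle|Dr|^3\rangle$.

For $f$ and $g$ on opposite sublattices, define
$$[f,g]=\big\langle g\,D^{-1}(f-\langle f\rangle)\big\rangle,$$
using the primitive of mean zero. Then $|[f,g]|\lesssim N\langle|f|\rangle\langle|g|\rangle$. If $\dot f=D\phi$ and $\dot g=D\psi+\rho$, summation by parts gives
$$\frac d{dt}[f,g]=\operatorname{Cov}(\phi,g)-\operatorname{Cov}(f,\psi)+[f,\rho],$$
where the covariances are taken with respect to $\langle\cdot\rangle$.

Consider the functional
$$\mathcal V=[\bar p,e]+[\bar r,\Pi]+\tfrac13[e,\Pi]-\tfrac\varepsilon4[r,p],\qquad|\mathcal V|\lesssim N\mu^6 .$$
Since $\langle r\rangle=\langle p\rangle=0$, the derivative of its first two terms is
$$\Big\langle(r-F)\bar p^{\,2}+\tfrac12(\bar F-\bar r)p^2+\bar F\bar V+\bar r\bar V-\bar r^{\,2}\bar F\Big\rangle-\varepsilon\langle F\rangle+[\bar r,\rho].$$
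The cubic part of the first average is exactly
$$\big\langle\bar r\,(\overline{r^2}-\bar r^{\,2})\big\rangle=\tfrac14\langle\bar r(Dr)^2\rangle .$$
By (7.1), terms of degree five or more are $O(\mu^{10})$. In quartic terms we may move all factors to the same index $n$, with error $O(\mu^9)$. Up to $O(\mu^9)$, therefore,
$$\frac d{dt}\big([\bar p,e]+[\bar r,\Pi]\big)=\tfrac14\langle\bar r(Dr)^2\rangle+\big\langle\tfrac1{12}r^4-\tfrac14r^2p^2\big\rangle-\tfrac\varepsilon2\langle r^2\rangle+[\bar r,\rho],$$
$$\frac d{dt}[e,\Pi]=-\tfrac14\langle(r^2-p^2)^2\rangle-\langle rp\rangle^2+\varepsilon^2+[e,\rho],$$
$$\varepsilon\frac d{dt}[r,p]=2\varepsilon^2-2\varepsilon\langle r^2\rangle .$$
Combining these gives
$$\dot{\mathcal V}=\tfrac14\langle\bar r(Dr)^2\rangle-\tfrac1{12}\langle p^4+r^2p^2\rangle-\tfrac13\langle rp\rangle^2-\tfrac16\varepsilon^2+O\big(\mu^9+N\mu^2\langle|Dr|^3\rangle\big).$$

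Let $H(t)=\langle|Dr|^2\rangle^{1/2}$. By Cauchy–Schwarz and (7.1),
$$\langle|\bar r|(Dr)^2\rangle\lesssim\mu^5H,\qquad\langle|Dr|^3\rangle\lesssim\mu^6H.$$
Since $N\le\mu^{-3}$, for small $\mu$ we obtain
$$\dot{\mathcal V}\le-\mu^8/7+C\mu^5H .$$
Integrate over $[0,T]$, where $T\ge CN\mu^{-2}$ and $C$ is large. It follows that the time average of $H$ is at least a constant times $\mu^3$. By Jensen's inequality and Parseval's identity,
$$\frac1T\int_0^T\frac1N\sum_k\theta_k^2E_k(t)\,dt\ge c_1\mu^6 .$$

Modes with $|\theta_k|<\mu/\Lambda$ contribute $O(\Lambda^{-2}\mu^6)$, because $\langle|x|^2\rangle\lesssim\mu^4$. So do modes with $|\theta_k|>\Lambda\mu$, because $\langle|\partial^2x|^2\rangle\lesssim\mu^8$. For a large fixed $\Lambda$, the remaining modes contribute at least $c_1\mu^6/2$. Their time-averaged energy per particle is therefore at least $c_1\varepsilon/(2\Lambda^2)$. ∎
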